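# Core Contraction: Shallow Quantum Machine Learning in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Variational quantum algorithms are designed and tested on classical simulators. Tensor network simulators such as TensorLy-Quantum return an objective together with its gradient. For global objectives, however, their cost can be exponential in the number of qubits $n$, even at constant depth. The best known approximation algorithm is polynomial, with a degree that grows rapidly with the depth. We introduce core contraction, which replaces the circuit by tensor networks of size $O(\log 1/\varepsilon)$. For any connectivity, any fixed depth and any fixed $\eta>0$, it computes an output probability and its entire gradient to additive error $\varepsilon$ in deterministic time $O(n\varepsilon^{-\eta})$. It also samples peaked shallow circuits in time $O(n^{1+\eta})$, improving on $n^{O(\log n)}$. For arbitrary connectivity, these bounds use a recent subexponential contraction theorem. Without that theorem, we prove the same bounds on lattices of every fixed dimension, and we give a polynomial-time sampler for arbitrary connectivity. The sampler answers a question of Coudron et al. (2026).

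## 1 Introduction

Quantum machine learning (QML) trains a parametrized circuit by following the gradient of an expectation value. Near-term hardware favors shallow circuits, so the classical cost of evaluating and differentiating them matters twice. It limits the models that can be studied without a quantum computer, and it sets the bar for quantum advantage.

Tensor networks are a standard tool for this task. TensorLy-Quantum (Patti et al., 2021) combines exact contraction with automatic differentiation, and its authors compute an Ising energy and its full gradient for 500 qubits and 5000 gates. They give no running-time guarantee. At fixed depth, light cones make any sum of local terms easy. The difficult objectives are global ones, such as output probabilities, fidelities and quantum kernels. For these, the cost of the best contraction path is exponential in the treewidth of the network (Markov and Shi, 2008), which can be proportional to $n$.

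Allowing an additive error $\varepsilon$ helps. Bravyi et al. (2021) achieved randomized time $O(n\varepsilon^{-2})$ on two-dimensional grids. Quasipolynomial algorithms followed for higher dimensions (Coble and Coudron, 2021; Dontha et al., 2022) and for arbitrary connectivity (Bravyi et al., 2024). The last work also gives an $n^{O(\log n)}$-time sampler for *peaked* circuits, in which some outcome has probability at least $1/\mathrm{poly}(n)$. The closest result to ours is due to Coudron et al. (2026), who estimate an output probability in time $\mathrm{poly}(n,1/\varepsilon)$ for any connectivity. The exponent given by their proof is doubly exponential in the depth, and they leave polynomial-time sampling open. Separately, the refutation of the Exponential Time Hypothesis (OpenAI, 2026; Claude, 2026) has led to subexponential algorithms for circuit amplitudes (Gheorghiu and Gupte, 2026; Meichanetzidis et al., 2026). Applied to a whole shallow circuit, these give time $2^{O(n/\sqrt{\log n})}$.

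We bring the exponent of $n$ down to one and make the exponent of $1/\varepsilon$ arbitrarily small, while also computing the gradient. Following Coudron et al., we separate a small core of qubits that often miss their target values, and we treat the rest by a cluster expansion (see also Barvinok, 2025; Mann and Waite, 2025). Their sum can have exponentially many terms in the size of the core, so faster contraction alone does not give our bound. Our new ingredient is a normalized expansion with two properties. First, all small clusters near the core can be absorbed into one tensor network, which leaves only $O(\varepsilon^{-\eta})$ arrangements of large clusters to enumerate. Second, its errors are summable over outcomes, which permits sampling.

## 2 Core Contraction

**Setting.** A circuit $U$ acts on $|0^n\rangle$ and has $d\ge1$ layers of disjoint one- and two-qubit gates. It is a *lattice circuit* if its qubits occupy distinct given points of $\mathbb Z^\nu$, for a fixed $\nu$, and its gates join nearest neighbors. Trainable gates have the form $e^{-i\theta_\alpha\sigma_\alpha/2}$, with $\sigma_\alpha$ Hermitian and $\sigma_\alpha^2=I$, and each has its own parameter. As in Coudron et al. (2026), arithmetic is exact. Each real operation, including $\exp$, $\log$ and a biased coin flip, costs one step.

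Let $X\in\{0,1\}^n$ be the measurement outcome. We may exchange the labels 0 and 1 on any qubit. Put $p_j=\Pr[X_j=1]$ and $q_j=p_j+1/n$. For an indexed family $a$, write $a_S$ for its restriction to $S$, and $a^S=\prod_{j\in S}a_j$.

Write $i\sim j$ if $i\ne j$ and their backward light cones intersect. Closed neighborhoods in this graph have at most $\Delta=4^d$ vertices. Let $N_r[A]$ be the set of qubits within distance $r$ of $A$. We use three standard facts.

- If $A$ and $B$ are at distance at least 2, then $X_A$ and $X_B$ are independent, since their light cones are disjoint and the input is a product state.
- The law of $X_A$ can be computed in time $2^{O(\Delta|A|)}$ by simulating its light cone.
- Greedy coloring splits the bits into $\Delta$ classes, each consisting of mutually independent bits.

Keeping only the class with the largest sum of $p_j$ over $J$ gives

$$\Pr[X_J=0]\le\exp\Big(-\frac1\Delta\sum_{j\in J}p_j\Big).\tag{1}$$

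Two sets *touch* if their distance is at most 3. From now on, *connected* and *component* refer to the graph joining qubits that touch, whose closed neighborhoods have at most $D=\Delta^3$ vertices. The letter $\gamma$ always denotes a nonempty connected set. At most $(eD)^{s-1}$ such sets of size $s$ contain a given qubit (Borgs et al., 2013). Those of size at most $t$ can be listed in time $D^{O(t)}$ by adding one vertex at a time (Patel and Regts, 2017).

**The core.** Given disjoint sets $T$ and $J$, we will estimate

$$\pi=\Pr[X_T=1,\ X_J=0]$$

with an error that is small relative to $\tau=\Pr[X_T=1]$. We first use the declumping device of Poisson approximation (Arratia et al., 1989). For $j\in J$, let

$$Y_j=X_j\prod_{i\in J:\ i\sim j,\ i>j}(1-X_i).$$

Then $X_J=0$ if and only if $Y_J=0$, because the largest $j\in J$ with $X_j=1$ has $Y_j=1$. Since $Y_j$ depends only on $X_{N_1[j]}$, the vectors $Y_A$ and $Y_B$ are independent when $A$ and $B$ do not touch. Moreover,

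$$\mathbb E\,Y^S\le q^S\qquad(S\subseteq J).\tag{2}$$

Indeed, $Y^S=0$ if $S$ contains a pair $i\sim j$, and otherwise $\mathbb E\,Y^S\le\mathbb E\,X^S=p^S$.

Let $L\ge1$ satisfy $\sum_{j\in J}q_j\le L$. For a parameter $\lambda\ge2$, put $\delta=1/(220D^2\lambda^2)$. A *core* is any set $H$ with

$$H\supseteq N_2[T]\cup\{j\in J:q_j>\delta\},\qquad |H|\le 2L/\delta.\tag{3}$$

Set $\Lambda=J\setminus H$ and $f=X^T\prod_{j\in J\cap H}(1-Y_j)$. Then $0\le f\le X^T$, and $f$ depends only on $X_{N_1[H]}$. By (3), $X_T$ is independent of $Y_\Lambda$.

**Expansion outside the core.** The next two lemmas adapt the induction of Dobrushin (1996) and the Möbius form of the cluster expansion (Kotecký and Preiss, 1986). For $A\subseteq\Lambda$, define

$$Z_A(z)=\mathbb E\prod_{j\in A}(1-z_jY_j),\qquad R_j=\frac1{10Dq_j}\ge2.$$

**Lemma 1.** *On the polydisc $|z_j|\le R_j$, the polynomial $Z_A$ has no zeros. Its analytic logarithm that vanishes at $0$ satisfies $|\log Z_A(z)|\le|A|/D$.*

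*Proof.* We have $Z_\emptyset=1$. We show by induction on $|A|$ that $|Z_A/Z_{A\setminus j}-1|\le1/(2D)$ for all $j\in A$, which also gives $Z_A\ne0$. Expand the product over subsets of $A$, and group the subsets containing $j$ by the component of $j$:

$$Z_A-Z_{A\setminus j}=\sum_{\gamma:\ j\in\gamma\subseteq A}(-z)^\gamma\,\mathbb E[Y^\gamma]\,Z_{A\setminus N_3[\gamma]}.$$

The set $A\setminus N_3[\gamma]$ arises from $A\setminus j$ by at most $D|\gamma|$ deletions. By induction,

$$|Z_{A\setminus N_3[\gamma]}/Z_{A\setminus j}|\le\big(1-\tfrac1{2D}\big)^{-D|\gamma|}\le2^{|\gamma|}.$$

Together with (2), this gives

$$|Z_A/Z_{A\setminus j}-1|\le\sum_{s\ge1}(eD)^{s-1}(5D)^{-s}=\frac1{(5-e)D}\le\frac1{2D}.$$

Finally, $Z_A$ is a product of $|A|$ such ratios, and each has a principal logarithm of modulus at most $1/D$. ∎

In particular, $Z(A):=\Pr[Y_A=0]\ge e^{-|A|/D}$. Define the random variable

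$$g(A)=Z(A)^{-1}\prod_{j\in A}(1-Y_j),$$

which has mean one. For $S\subseteq\Lambda$, put

$$\phi(S)=\sum_{A\subseteq S}(-1)^{|S\setminus A|}\log Z(A),\qquad \hat g(S)=\sum_{A\subseteq S}(-1)^{|S\setminus A|}g(A).$$

**Lemma 2.** *Let $u_j=40Dq_j$, and let $S\subseteq\Lambda$ be nonempty.*

1. *$\phi(S)=0$ unless $S$ is connected.*
2. *$\hat g(S)$ is the product of $\hat g(\gamma)$ over the components $\gamma$ of $S$, and $\mathbb E\,\hat g(S)=0$.*
3. *$|\phi(S)|\le u^S$ and $\mathbb E|\hat g(S)|\le u^S$.*

*Proof.* Suppose $S$ splits into nonempty parts $S_1,S_2$ that do not touch. Then $Z(A)=Z(A\cap S_1)Z(A\cap S_2)$ for $A\subseteq S$, and likewise for $g$. Hence $\phi(S)=0$ and $\hat g(S)=\hat g(S_1)\hat g(S_2)$. The mean of $\hat g(S)$ vanishes because every $g(A)$ has mean one.

For $h$ analytic on the closed polydisc, Cauchy's formula on the circles $|z_j|=R_j$ gives

$$\sum_{A\subseteq S}(-1)^{|S\setminus A|}h(\mathbf 1_A)=\underset{|z_j|=R_j}{\operatorname{avg}}\ h(z)\prod_{j\in S}\Big(\frac{z_j}{z_j-1}-1\Big).$$

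Each factor in the product has modulus at most $1/(R_j-1)\le u_j/2$. First take $h=\log Z_S$, for which $|h|\le|S|/D\le2^{|S|}$. Then take the random function $h=Z_S(z)^{-1}\prod_{j\in S}(1-z_jY_j)$. By Lemma 1 and (2),

$$\mathbb E|h(z)|\le e^{|S|/D}\prod_{j\in S}(1+R_jq_j)\le e^{1.1|S|/D}\le2^{|S|}.$$

These two choices prove part 3. ∎

Möbius inversion now gives the exact formulas

$$\log Z(\Lambda)=\sum_{\gamma\subseteq\Lambda}\phi(\gamma),\qquad \frac{\pi}{Z(\Lambda)}=\sum_{S\subseteq\Lambda}\mathbb E[f\hat g(S)].\tag{4}$$

**Truncation.** Call a component *large* if it has more than $\ell$ qubits, and *small* otherwise. Let $W(S)$ be the union of the large components of $S$. We use two modes.

- *Plain mode:* $\lambda=2$ and $\ell=0$.
- *Fast mode:* $\lambda$ is a large constant chosen below, and $\ell=\lceil\log_2(2D\delta^{-1}\log\lambda)\rceil\ge1$.

In both modes, set

$$Q=40DL,\qquad\beta=e^{-L-3},\qquad t=\Big\lceil\frac{2Q+L+3}{\log\lambda}\Big\rceil\le1+\frac{84DL}{\log\lambda},\tag{5}$$

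so that $\lambda^{-t}e^{2Q}\le\beta$. We truncate (4) to

$$\widetilde Z=\exp\sum_{\gamma\subseteq\Lambda,\ |\gamma|\le t}\phi(\gamma),\qquad B=\sum_{S\subseteq\Lambda,\ |W(S)|\le t}\mathbb E[f\hat g(S)].\tag{6}$$

The second sum places no limit on the number of small components.

**Lemma 3.** *$|\log\widetilde Z-\log Z(\Lambda)|\le\beta$ and $|B-\pi/Z(\Lambda)|\le\beta\tau$.*

*Proof.* On $\Lambda$ we have $eDu_j\le1/(2\lambda^2)$ and $\sum_ju_j\le Q$. Counting each connected set from one of its vertices gives

$$\sum_{\gamma\subseteq\Lambda,\ |\gamma|=s}u^\gamma\le Q(2\lambda^2)^{1-s}.\tag{7}$$

The first error is therefore at most $2Q(2\lambda^2)^{-t}\le\beta$.

Since $X_T$ is independent of $Y_\Lambda$, we have $|\mathbb E[f\hat g(S)]|\le\tau u^S$. The second error is thus at most $\tau\lambda^{-t}\sum_Su^S\lambda^{|W(S)|}$, and it suffices to bound this last sum by $e^{2Q}$. In plain mode it equals $\prod_j(1+2u_j)\le e^{2Q}$. In fast mode every large component satisfies $|\gamma|\le2(|\gamma|-1)$. A set is determined by its components, so by (7) the sum is at most

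$$\prod_{\gamma\subseteq\Lambda}\big(1+u^\gamma\lambda^{2(|\gamma|-1)}\big)\le\exp\Big(Q\sum_{s\ge1}2^{1-s}\Big)=e^{2Q}.\qquad∎$$

**From clusters to tensor networks.** Suppose a component $\gamma$ of $S$ does not touch $H$. Then $\hat g(\gamma)$ has mean zero and is independent of $f\hat g(S\setminus\gamma)$, so $S$ contributes nothing to $B$.

Let $\mathcal W$ consist of the sets $W\subseteq\Lambda$ of size at most $t$ whose components are all large and all touch $H$. Let $\mathcal V(W)$ consist of the sets $V\subseteq\Lambda\setminus N_3[W]$ whose components are all small and all touch $H$. Both families contain the empty set. Writing $S=W\cup V$ and expanding $\hat g(W)$ gives

$$B=\sum_{W\in\mathcal W}\sum_{A\subseteq W}\frac{(-1)^{|W\setminus A|}}{Z(A)}\,I(W,A),\tag{8}$$

where

$$I(W,A)=\mathbb E\Big[f\prod_{j\in A}(1-Y_j)\sum_{V\in\mathcal V(W)}\hat g(V)\Big].$$

**Lemma 4.** *In both modes, $|\mathcal W|\le(2eD)^t\exp(D|H|2^{-\ell})$. In fast mode the following also hold, with implied constants depending only on $d$ and $\lambda$.*

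1. *The sum (8) has at most $(4e^2D)^t$ terms.*
2. *Each $I(W,A)$ is the value of a network of $O(L)$ tensors with binary wires, bounded degree and bounded entries. It can be built in time $\mathrm{poly}(L)$.*
3. *The tensors can be placed at qubits, $O(1)$ per qubit, so that every wire spans distance $O(1)$.*

*Proof.* Every component of a set in $\mathcal W$ meets $N_3[H]$, which has at most $D|H|$ qubits. Bounding a sum over sets by a product over possible components, as before,

$$\frac{|\mathcal W|}{(2eD)^t}\le\sum_{W\in\mathcal W}(2eD)^{-|W|}\le\exp\Big(D|H|\sum_{s>\ell}2^{-s}\Big)=\exp(D|H|2^{-\ell}).$$

In fast mode, $D|H|2^{-\ell}\le L/\log\lambda\le t$. Each $W$ has at most $2^t$ subsets, which proves part 1.

Every $V\in\mathcal V(W)$ lies in $K=(\Lambda\cap N_{3\ell}[H])\setminus N_3[W]$. Encode an arbitrary $V\subseteq K$ by bits $v_j$, and define a factor $c_j(v,X)$ for each $j\in K$. If $v_j=0$, set $c_j=1$. Otherwise, let $\gamma$ be the component of $j$ in $V$, and set

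$$c_j=\begin{cases}0&\text{if }\gamma\text{ is large or does not touch }H,\\ \hat g(\gamma)&\text{if }\gamma\text{ is small, touches }H,\text{ and }j=\min\gamma,\\ 1&\text{otherwise.}\end{cases}$$

Lemma 2 gives

$$\sum_v\prod_{j\in K}c_j=\sum_{V\in\mathcal V(W)}\hat g(V).$$

Exploring $V$ from $j$ for $\ell$ steps either finds all of $\gamma$ or shows that it is large. Hence $c_j$ depends only on bits of $v$ and $X$ in $N_{3\ell}[j]$. It has modulus at most $(2e)^\ell$, and its table takes constant time to compute.

All bits of $X$ that occur in $I(W,A)$ lie in $\Omega=N_1[H\cup K\cup W]$, a set of size $O(L)$. Their law is

$$\Pr[X_\Omega=y]=\langle0|U_\Omega^\dagger\,(|y\rangle\langle y|\otimes I)\,U_\Omega|0\rangle,$$

where $U_\Omega$ consists of the $O(L)$ gates in the backward light cone of $\Omega$. Thus $I(W,A)$ is a sum of a product of $O(L)$ local factors, taken over $y$, $v$ and the wires of $U_\Omega$ and $U_\Omega^\dagger$. Each factor involves $O(1)$ bits at nearby qubits, and each bit occurs in $O(1)$ factors. Replacing each bit by a copy tensor at its qubit proves parts 2 and 3. ∎

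**Contracting the networks.** For arbitrary connectivity we use the following result. It is the fixed-arity case of Theorem 68(b) in the preprint *A Refutation of #ETH via Ring CSPs, and Its Algorithmic Consequences* (2026).

**Contraction Theorem (cited).** *Fix $k$. Let $G_1,\dots,G_m$ be complex matrices of operator norm at most one, each acting on at most $k$ of $N$ qubits, with entries computable to any number of bits in time polynomial in that number. Then $\langle0|G_m\cdots G_1|0\rangle$ can be computed deterministically within $2^{-b}$ in time $2^{O(m/\sqrt{\log(m+2)})}\,\mathrm{poly}(N,b)$.*

**Lemma 5.** *Each network of Lemma 4 can be evaluated within $2^{-b}$ in time $2^{o(L)}\mathrm{poly}(b)$. For lattice circuits, this does not require the Contraction Theorem.*

*Proof.* Let $m=O(L)$ be the number of tensors. On a lattice we use the shifting method (Hochbaum and Maass, 1985). Tile $\mathbb Z^\nu$ by cubes of side $r=\lceil m^{1/(\nu+1)}\rceil$. Each wire has bounded length, so it is cut by $O(1)$ of the $r$ diagonal shifts of the tiling. Some shift therefore cuts $O(m/r)$ wires. Sum over the values of these wires, evaluating each occupied cube by brute force. This takes time

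$$\mathrm{poly}(m)\,2^{O(m/r+r^\nu)}=2^{O(m^{\nu/(\nu+1)})}.$$

In general, give each wire its own qubit and order the tensors. Write a tensor as $M(a,a')$, where $a$ indexes its wires to earlier tensors and $a'$ its wires to later ones. Replace it by the gate

$$\sum_{a,a'}M(a,a')\,|0,a'\rangle\langle a,0|.$$

The all-zero amplitude of the resulting circuit is the value of the network. That value is a sum of $2^{O(m)}$ products of $m$ bounded entries, so rounding the entries to $O(b+m)$ bits changes it by at most $2^{-b-1}$. Divide each gate by a constant to make its norm at most one, and apply the Contraction Theorem with $b+O(m)$ bits. ∎

**Proposition 6.** *Given $T,J,L$ and a core, one can deterministically compute $\widetilde B$ such that*

$$|\widetilde Z\widetilde B-\pi|\le\tfrac12e^{-L}\big(\tau+e^{-L^2}\big).\tag{9}$$

*Computing $\widetilde B$ takes time at most $C$. So does computing all terms $\phi(\gamma)$ in (6) whose set contains a given qubit. In plain mode, $C=\exp(2^{O(d)}L)$. In fast mode, for fixed $d$ and $\eta>0$ and a suitable $\lambda=\lambda(d,\eta)$, we have $C=O(e^{\eta L})$.*

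*Proof.* For $|A|\le t$, the number $Z(A)$ is read off the law of $X_{N_1[A]}$ in time $2^{O(\Delta^2t)}$. The same bound therefore covers all terms $\phi(\gamma)$ through one qubit.

To list $\mathcal W$, first list the large connected subsets of $\Lambda$ of size at most $t$ that touch $H$. Then add them one at a time in list order, keeping them mutually non-touching and of total size at most $t$. Every partial union belongs to $\mathcal W$, so this takes time $|\mathcal W|(1+|H|)D^{O(t)}$.

In plain mode $\mathcal V(W)=\{\emptyset\}$, and we compute $I(W,A)$ exactly from the law of $X_{N_1[H\cup W]}$. Both $|H|$ and $t$ are $O(D^2L)$, which gives the stated $C$.

In fast mode, the coefficients in (8) have total modulus $2^{O(L)}$. Lemma 5 with $b=O(L^2)$ thus gives $|\widetilde B-B|\le\beta e^{-L^2}$. The total cost is $2^{O(\Delta^2t)}2^{o(L)}$, where the constant in the first exponent is absolute. By (5), a large enough constant $\lambda$ makes the first factor $O(e^{\eta L/2})$. With this $\lambda$ fixed, the second factor is also $O(e^{\eta L/2})$.

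In either mode, Lemma 3 and the bounds $\widetilde Z\le2$ and $\pi\le\tau$ give

$$|\widetilde Z\widetilde B-\pi|\le\widetilde Z\,\Big|\widetilde B-\frac\pi{Z(\Lambda)}\Big|+\pi\,\Big|\frac{\widetilde Z}{Z(\Lambda)}-1\Big|\le2\beta(\tau+e^{-L^2})+2\beta\tau.$$

Since $4\beta\le e^{-L}/2$, this proves (9). ∎

## 3 Performance

Core contraction gives the following guarantees.

**Theorem 1.** *Fix $d$ and $\eta>0$. Let $U$ be a depth-$d$ circuit on $n$ qubits with arbitrary connectivity, and let $0<\varepsilon\le1/2$.*

*(a) Let $P$ be the probability that the qubits in a given set $J$ are measured as a given string $x$. A deterministic algorithm computes $P$ and all derivatives $\partial P/\partial\theta_\alpha$, each within $\varepsilon$, in total time $O(n\varepsilon^{-\eta})$.*

*(b) Suppose we are given $\kappa>0$ such that some unspecified $n$-bit outcome has probability at least $\kappa$. A randomized algorithm samples the output distribution within total variation distance $\varepsilon$ in time $O\big(n\,(n/(\kappa\varepsilon))^{\eta}\big)$.*

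**Theorem 2.** *For every depth $d$ and arbitrary connectivity, task (a) can be done in time $n\,(1/\varepsilon)^{2^{O(d)}}$ and task (b) in time $(n/(\kappa\varepsilon))^{2^{O(d)}}$. The implied constants are absolute.*

Theorem 2 and the lattice case of Theorem 1 do not use the Contraction Theorem. Theorem 2 already settles the sampling question of Coudron et al. (2026). It also lowers their exponent from doubly to singly exponential in $d$. At constant $\varepsilon$, task (a) therefore stays polynomial up to depth $c\log\log n$ for an absolute $c>0$.

| Method | Connectivity | Output probability | Peaked sampling |
|---|---|---|---|
| Exact contraction, as in Patti et al. (2021) | any | $2^{O(n)}$, with gradient | not treated |
| Bravyi et al. (2021) | 2D grid | $O(n\varepsilon^{-2})$, randomized | not treated |
| Bravyi et al. (2024) | any | $n^{O(\log n)}$ | $n^{O(\log n)}$ |
| Coudron et al. (2026) | any | $\mathrm{poly}(n,1/\varepsilon)$ | left open |
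| **Theorem 1** | any | $O(n\varepsilon^{-\eta})$, with gradient | $O(n^{1+\eta})$ |

*Table 1: Worst-case running times at fixed depth, for $\varepsilon,\kappa\ge1/\mathrm{poly}(n)$ and any fixed $\eta>0$.*

We prove both theorems together, using fast mode for the first and plain mode for the second. In fast mode, Proposition 6 is applied with $\eta$ divided by a sufficiently large constant depending on $d$.

**Proof of (a).** Relabel the outcomes so that $x=0$, and compute all $p_j$. Write $P=\langle\psi|\Pi|\psi\rangle$, with $\psi=U|0^n\rangle$ and $\Pi$ a projector. Since $\|\partial_\alpha\psi\|=1/2$,

$$|\partial_\alpha P|\le2\,\|\Pi\psi\|\,\|\partial_\alpha\psi\|=\sqrt P.$$

If $\sum_{j\in J}p_j>2\Delta\log(1/\varepsilon)$, then (1) gives $P\le\varepsilon^2$. In that case we return zero for the value and for every derivative.

Otherwise, take

$$T=\emptyset,\qquad L=2\Delta\log(1/\varepsilon)+1+2^d,\qquad H=\{j\in J:q_j>\delta\}.$$

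Then $|H|\le L/\delta$, and Proposition 6 gives $P$ within $e^{-L}\le\varepsilon$ in time $O(nC)$.

For the gradient we use the parameter-shift rule (Mitarai et al., 2018):

$$\partial_\alpha P=\tfrac12(P_\alpha^+-P_\alpha^-),$$

where $P_\alpha^\pm$ is the probability with $\theta_\alpha$ shifted by $\pm90^\circ$. Let $F$ be the set of at most $2^d$ outputs whose light cones contain gate $\alpha$. A shift preserves the graph and the joint law of the bits outside $F$. It raises $\sum_Jq_j$ by at most $2^d$, so the same $L$ is valid. The set $H_\alpha=H\cup N_1[F]$ satisfies (3) for both shifted circuits.

For $j\in J\setminus H_\alpha$, the variable $Y_j$ involves no bit of $F$. Hence $\phi(\gamma)$ is unchanged for every $\gamma\subseteq J\setminus H_\alpha$. The new $\log\widetilde Z$ is therefore the stored one minus the terms whose sets meet $N_1[F]$. This update and the two new values of $\widetilde B$ cost $2^{O(d)}C$, independently of $n$.

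There are at most $dn$ parameters, so the total time is $2^{O(d)}nC$. Since $L=O(\Delta\log(1/\varepsilon))$, both claimed bounds follow. ∎

**Proof of (b).** Relabel the outcomes so that every $p_j\le1/2$. Either value of bit $j$ then has probability at most $1-p_j$. The argument for (1) thus applies to every outcome, and it gives $\sum_jp_j\le\Delta\log(1/\kappa)$.

Let $|X|$ be the number of ones. Hölder's inequality over the color classes, as in Janson (2004), yields

$$\mathbb E\,e^{|X|/\Delta}\le\prod_j\big(1+(e-1)p_j\big)^{1/\Delta}\le\kappa^{-2}.$$

Put $w=\lceil\Delta\log(2/(\varepsilon\kappa^2))\rceil$. Markov's inequality gives $\Pr[|X|>w]\le\varepsilon/2$. We also have

$$\sum_{|T|\le w}\Pr[X_T=1]\le\Delta^w\,\mathbb E\,(1+1/\Delta)^{|X|}\le\Delta^w\kappa^{-2}.\tag{10}$$

Take $L=\log\big(4n\Delta^w/(\varepsilon\kappa^2)\big)$. This is at least each of $w$, $\log(n+1)$ and $\sum_jq_j$. For $|T|\le w$ and $\max T\le b\le n$, with $\max\emptyset=0$, define

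$$\pi(T,b)=\Pr[X_T=1,\ X_{\{1,\dots,b\}\setminus T}=0],\qquad\pi(T,n+1)=0.$$

The set $N_2[T]\cup\{j:q_j>\delta\}$ has size at most $\Delta^2L+L/\delta$, so it is a core. Proposition 6 therefore estimates $\pi(T,b)$ in time $O(nC)$. Its error is at most the right side of (9), which we call $E_T$. There are at most $(n+1)^w\le e^{L^2}$ sets $T$, so (10) gives

$$\sum_{|T|\le w}E_T\le\tfrac12e^{-L}(\Delta^w\kappa^{-2}+1)\le\frac\varepsilon{4n}.\tag{11}$$

We sample from these approximate marginals (compare Bremner et al., 2017), locating the ones from left to right by binary search. A node $(T,a,b)$, with $\max T\le a<b\le n+1$, is the event that the first $|T|$ ones are at $T$ and the next lies in $(a,b]$. Position $n+1$ means that no further one occurs. The node has probability $\pi(T,a)-\pi(T,b)$. Starting from $(\emptyset,0,n+1)$, repeat the following.

1. If $b>a+1$, split the interval at its midpoint. Estimate the probabilities of the two children, replacing negative estimates by zero. Choose a child in proportion to the estimates, or uniformly if both vanish.
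2. If $b=a+1=n+1$, output the string with ones at $T$.
3. If $b=a+1\le n$ and $|T|<w$, move to $(T\cup\{b\},b,n+1)$, which is the same event.
4. If $b=a+1\le n$ and $|T|=w$, stop with an arbitrary output.

With exact probabilities, this procedure can be coupled to $X$ so that it returns $X$ unless $|X|>w$.

Consider a split whose children have probabilities $r_0,r_1$ and estimates $\tilde r_0,\tilde r_1$. Each estimate is off by at most $2E_T$. The algorithm picks child 0 with a probability $\rho$ that satisfies $\tilde r_0(1-\rho)=\tilde r_1\rho$. Couple the exact and approximate runs optimally at each split. The probability that they first separate at this node is at most

$$|r_0-(r_0+r_1)\rho|=|(r_0-\tilde r_0)(1-\rho)-(r_1-\tilde r_1)\rho|\le2E_T.$$

Each $T$ has at most $n$ splitting nodes. By (11), the runs separate with probability at most $\varepsilon/2$. The total variation error is therefore at most $\varepsilon$.

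A run makes $O((w+1)\log(n+1))=O(L^2)$ estimates and takes time $O(nL^2C)$. Since $L\le2^{O(d)}\log(n/(\kappa\varepsilon))$, both claimed bounds follow. ∎

Standard dilations (Bravyi et al., 2021, 2024) carry the result over to the usual global objectives of QML.

**Corollary 3.** *Let $U$ and $U'$ have fixed depth, and let $\mu=\langle0^n|U^\dagger(\bigotimes_jO_j)U|0^n\rangle$ for single-qubit operators $O_j$. For every fixed $\eta>0$, each quantity below and all its partial derivatives can be computed within $\varepsilon$ in deterministic time $O(n\varepsilon^{-\eta})$:*

1. *the kernel $|\langle0^n|U'^\dagger U|0^n\rangle|^2$;*
2. *$\mu$, when $0\preceq O_j\preceq I$;*
3. *$|\mu|^2$, when $\|O_j\|\le1$.*

*Proof.* The kernel is an output probability of $U'^\dagger U$. For part 2, give each qubit an ancilla and apply a gate with

$$|\psi\rangle|0\rangle\mapsto\sqrt{O_j}\,|\psi\rangle|0\rangle+\sqrt{I-O_j}\,|\psi\rangle|1\rangle.$$

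Then $\mu$ is the probability that all ancillas read zero. For part 3, choose two-qubit unitaries $\widetilde O_j$ whose ancilla-zero blocks are $O_j$. Then $|\mu|^2$ is the all-zero probability of $U^\dagger(\bigotimes_j\widetilde O_j)U$. Each parameter now occurs twice, so we apply Theorem 1(a) with error $\varepsilon/2$ and add its two derivatives. ∎

Subexponential counting is unavoidable in the general case of Theorem 1. Take a 3-CNF formula on $N$ variables, each occurring a bounded number of times. A constant-depth circuit can prepare the uniform superposition of assignments and write each clause value into its own ancilla. The probability that all ancillas read one is the number of solutions divided by $2^N$. Theorem 1(a) with $\varepsilon=2^{-N-2}$ therefore counts the solutions in $O(N2^{\eta N})$ operations, for every $\eta>0$.

## 4 Conclusions

Core contraction reduces an output probability of a shallow circuit to local computations and tensor networks whose size does not depend on the number of qubits. The value and the full gradient then cost time linear in $n$ and subpolynomial in $1/\varepsilon$, whatever the connectivity. The same expansion samples peaked circuits in almost linear time.

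These results are asymptotic. The constants grow very quickly with $d$ and $1/\eta$, and we have not implemented the method, so we claim no speedup on the benchmarks of Patti et al. (2021). For a general product observable we obtain the magnitude of the mean value but not its sign. Bravyi et al. (2021) recover the sign on two-dimensional grids, and doing so in polynomial time for arbitrary connectivity remains open.
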